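\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\MU}{\mathrm{MU}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\title[Segal and Borsuk--Ulam]{The rate of convergence in the Segal conjecture and the asymptotic Borsuk--Ulam problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ and $W$ be representations of a finite group. We determine, up to a sublinear error, for which $j$ and $k$ there is an equivariant map between the unit spheres of $jV$ and $kW$. Asymptotically, the only obstructions are the $K$-theoretic ones on cyclic subquotients. As an application, we show that a finite $p$-group satisfies a Borsuk--Ulam theorem with a linear bound if and only if it is abelian, and we find the best constant. The same method computes the rate of convergence in the Segal conjecture for every element of the augmentation ideal of the Burnside ring of a $p$-group.
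\end{abstract}

\maketitle

\section{Introduction}

The Segal conjecture identifies the stable cohomotopy $\pi^0(BG)$ of the classifying space of a finite group with a completion of the Burnside ring $A(G)$. It was proved by Lin and Gunawardena for groups of prime order~\cite{Lin80,Gun80} and by Carlsson in general~\cite{Car84}. For $C_p$ there are now conceptual proofs by descent to forms of topological Hochschild homology, due to Hahn--Wilson~\cite{HW21}, Angelini-Knoll--Zou~\cite{AKZ25} and Nikolaus~\cite{Nik26}. These proofs study the completion of a norm at an Euler class.

All of these are statements about a limit. If $G$ is a $p$-group and $0\ne x\in A(G)$, they imply that each multiple $p^ex$ is nonzero on some skeleton $BG^{(n)}$, but they do not say which. For $C_2$ this quantitative question belongs to the study of vector fields on spheres~\cite{Ada62,Lan69}, and related questions for cyclic $p$-groups are treated in~\cite{BHZ24}. Our first result answers it to leading order for all $p$-groups. For $x\in A(G)$ write $|x^L|$ for its mark at a subgroup $L$. For an abelian $p$-group $L$ put
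\[
\nu(L)=|L|-|L^p|,
\]
where $L^p$ is the subgroup of $p$-th powers.

\begin{thm}[Rate of convergence]\label{thm:rate}
Let $G$ be a finite $p$-group and let $x\in A(G)$ have augmentation zero. Let $p^{e(n)}$ be the order of $x$ in $\pi^0(BG^{(n)})$. Then
\[
\lim_{n\to\infty}\frac{e(n)}{n}=\max\left\{\frac{1}{2\nu(L)} : L\le G \text{ abelian},\ |x^L|\neq 0\right\}.
\]
\end{thm}

\noindent Here and below the maximum of the empty set is $0$. So if $x\neq 0$ has nonzero marks only at nonabelian subgroups, then $e(n)$ tends to infinity by Carlsson's theorem, but more slowly than any linear function. Theorem~\ref{thm:rate} is proved in Section~\ref{sec:rate}.

\medskip
The geometric form of the question is the Borsuk--Ulam problem: for which representations $V$ and $W$ is there a $G$-map $S(V)\to S(W)$ of unit spheres? Let $b_G(n)$ be the least dimension of a real representation $W$ with $W^G=0$ that receives such a map from some $V$ of dimension at least $n$. The Borsuk--Ulam theorem says that $b_{C_2}(n)=n$. Using the Segal conjecture, Bartsch proved that $b_G(n)\to\infty$ exactly when $G$ is a $p$-group~\cite{Bar92}. His proof gives no rate.

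For cyclic $p$-groups much more is known. There are linear lower bounds from $K$-theory~\cite{Bar90}, and Stolz~\cite{Sto89} and Meyer~\cite{Mey98} constructed maps that come close to these bounds. Nagasaki showed that a map lowering the dimension exists for every finite group that is not elementary abelian~\cite{Nag21}. To our knowledge, the order of growth of $b_G$ was not known for general $p$-groups.

We solve the problem asymptotically for every finite group and every pair of representations. Let $V\neq 0$ and $W$ be complex representations of $G$. A map $S(jV)\to S(kW)$ with $j\geq1$ can exist only if
\begin{equation}\label{eq:iso}
V^H\neq 0\ \Longrightarrow\ W^H\neq 0\qquad\text{for all } H\le G.
\end{equation}
If \eqref{eq:iso} holds, such a map exists for $k$ large, by obstruction theory. Let $\kappa(j)$ be the least such $k$. For a cyclic group $C$ of prime power order and a sum $U=\chi_1\oplus\dots\oplus\chi_d$ of nontrivial characters of $C$, put
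\[
w_C(U)=|\ker\chi_1|+\dots+|\ker\chi_d|.
\]
Define
\[
c(V,W)=\max\frac{w_{H/K}(V^K)}{w_{H/K}(W^K)},
\]
where the maximum is over all $K\trianglelefteq H\le G$ such that $H/K$ is cyclic of prime power order, $W^H=0$ and $W^K\neq0$.

\begin{thm}[Asymptotic Borsuk--Ulam theorem]\label{thm:BU}
Let $G$ be a finite group and let $V$ and $W$ satisfy \eqref{eq:iso}. Then
\[
\lim_{j\to\infty}\frac{\kappa(j)}{j}=c(V,W).
\]
\end{thm}

\noindent The inequality $\kappa(j)\ge c(V,W)j$ is the classical $K$-theory bound. The content of the theorem is the existence of the maps, which are maps of spaces and not only stable maps. Real representations are covered too, since the complexification of $V$ is $2V$. The proof is in Section~\ref{sec:spheres}.

\begin{cor}\label{cor:nonabelian}
If $G$ is a nonabelian $p$-group, then $b_G(n)/n\to0$. In fact there are fixed representations $V\neq0$ and $W$ with $W^G=0$, and $G$-maps $S(jV)\to S(k_jW)$ with $k_j/j\to 0$.
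\end{cor}

\begin{proof}
Let $V$ be irreducible of dimension greater than one, so that $V^{[G,G]}=0$. Let $W$ be the sum of the characters of order $p$. Every proper subgroup fixes a nonzero vector of $W$, so \eqref{eq:iso} holds and only $H=G$ occurs in $c(V,W)$. If $G/K$ is cyclic then $V^K=0$. Hence $c(V,W)=0$.
\end{proof}

\noindent For example, the quaternion group $Q_8$ acts freely on $S^{4j-1}$, and this sphere maps equivariantly to a fixed point free representation sphere of dimension $o(j)$. For abelian groups we get the exact constant, in Section~\ref{sec:constant}.

\begin{thm}\label{thm:constant}
Let $G$ be an abelian group of exponent $p^a>1$, and let $g_i$ be the number of elements of order dividing $p^i$. Then
\[
\lim_{n\to\infty}\frac{n}{b_G(n)}=1+\left(1-\frac1{g_1}\right)(g_1+g_2+\dots+g_{a-1}).
\]
\end{thm}

\noindent The limit is $1$ for elementary abelian groups, $p^{a-1}$ for $C_{p^a}$, and $p^2$ for $C_{p^2}\times C_p$.

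\medskip
The main difficulty is that the maps in Theorem~\ref{thm:BU} lie far outside the stable range. Even stably, the obstructions involve the homotopy groups of spheres in unbounded degrees. We compute none of them. In Section~\ref{sec:euler} we show, using valuations, that the $K$-theory inequalities force one Euler class to be integral over the other in complex bordism. In Section~\ref{sec:nil} we turn a small surplus of copies of $W$ into Adams--Novikov filtration proportional to the dimension. The nilpotence theorem~\cite{DHS88} then kills the stable obstruction. Finally we destabilize one block at a time, using the part of the map already built to stay in the metastable range.

Several ingredients have precedents. Reduction to abelian subgroups by flag manifolds is Quillen's method, in the form used in~\cite{MNN19}. The redundant coordinates in Proposition~\ref{prop:stable} are a version of the Kolmogorov--Ostrand covering trick, as used in~\cite{Dra09}. The stable Euler class as a complete obstruction in the metastable range is classical~\cite{CJ98,KW10}, and it underlies the constructions of Stolz and Meyer.

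\subsection{Outlook}
We determine only the leading terms. Where the limits above vanish, we do not know the true order of growth. Our error terms come from the vanishing curve of the Adams--Novikov spectral sequence, which Hopkins and Smith conjectured to grow like $n^{1/2+o(1)}$; see~\cite{Bur22}.

\begin{quest}
Is $b_{Q_8}(n)=n^{1/2+o(1)}$?
\end{quest}

For $\mathrm{Pin}(2)$, the stable problem behind Furuta's $10/8$ theorem was solved exactly in~\cite{HLSX22}, and the answer differs from the $K$-theory bound by a bounded amount.

\begin{quest}
Does Theorem~\ref{thm:BU} extend to compact Lie groups? When is $\kappa(j)-c(V,W)j$ bounded?
\end{quest}

\subsection{Conventions}
We use the following notation.
\begin{itemize}
\item Representations are unitary, except in the definition of $b_G$. We write $S^V$ for the one point compactification of $V$ and $a_V\colon S^0\to S^V$ for the inclusion.
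\item $\widehat L$ is the character group of an abelian group $L$, written additively.
\item $W_GK$ is the Weyl group $N_G(K)/K$.
\item A Borel $Q$-spectrum is a functor from $BQ$ to spectra. We write $\otimes$ for the smash product and omit $\Sigma^\infty$.
\item $EG$ has finite skeleta $EG^{(n)}$, and $BG^{(n)}=EG^{(n)}/G$.
\end{itemize}

\section{Euler classes in complex bordism}\label{sec:euler}

This section contains the algebra behind both upper bounds. Let $P$ be an abelian $p$-group and consider the commutative ring
\[
R=\bigoplus_i \MU_{(p)}^{2i}(BP).
\]
Write $e(U)\in R$ for the Euler class of a representation $U$, and let $I$ be the ideal generated by the Euler classes of characters. By~\cite{Lan70}, $R$ is a quotient of the graded power series ring over $\MU_{(p)}^*$ on the Euler classes of a basis of $\widehat P$. So $I$ is the kernel of restriction to a point, and homogeneous power series can be evaluated at Euler classes. The formal group law gives three facts:
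\begin{itemize}
\item $e(\chi+\chi')$ lies in the ideal $(e(\chi),e(\chi'))$;
\item $e(\chi)-e(\chi')$ is a unit multiple of $e(\chi-\chi')$;
\item $e(m\chi)$ is a unit multiple of $e(\chi)$ if $p\nmid m$.
\end{itemize}

Let $\phi\colon R\to\cO$ be any ring homomorphism to a valuation ring. We write $v$ for the valuation composed with $\phi$, and $v(I)$ for its minimum on $I$. The characters with $\phi e(\chi)=0$ form a subgroup of $\widehat P$. They are therefore the characters that are trivial on some subgroup $L\le P$, which we call the \emph{support} of $\phi$. The element $\phi e(\chi)$ depends only on $\chi|_L$, and distinct characters of $L$ give distinct elements of $\cO$.

\begin{lem}\label{lem:valuation}
Let $\phi$ have support $L$.
\begin{enumerate}
\item There are values $\delta_K\ge0$, indexed by the subgroups $K\le L$ with $L/K$ cyclic and nontrivial, such that for every representation $U$ of $P$ with $U^L=0$,
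\[
v(e(U))=\sum_K\delta_K\, w_{L/K}(U^K).
\]
\item If $L\neq1$, then $v(p)\ge\nu(L)\,v(I)$.
\item The composite $A(P)\to R\to\cO$ sends $x$ to $|x^L|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be a homogeneous power series over $R$ and let $z_1,\dots,z_m$ be Euler classes of characters. The divided differences of $f$ are again power series, so Newton's interpolation formula is an identity in $R$:
\[
f(0)=\sum_{i=1}^m f[z_1,\dots,z_i]\prod_{l<i}(-z_l)+f[z_1,\dots,z_m,0]\prod_{l\le m}(-z_l).
\]
Suppose that the $\phi(z_i)$ are distinct and that $\phi(f(z_i))=0$ for all $i$. Since $\cO$ is a domain, $\phi$ kills each $f[z_1,\dots,z_i]$. Hence $v(f(0))\ge\sum_i v(z_i)$.

For $0\ne\chi\in\widehat L$ write $v(\chi)$ for the valuation of the Euler class of any extension of $\chi$ to $P$. It is finite. Applying the last inequality to $[p](z)-e(\chi)$ and to $[p](z)/z$ gives
\[
\delta(\chi):=v(\chi)-\sum_{p\psi=\chi}v(\psi)\ \ge\ 0
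\qquad\text{and}\qquad
v(p)\ \ge \sum_{\chi \text{ of order } p}v(\chi),
\]
where the sums are over characters of $L$. Iterating the definition of $\delta$,
\begin{equation}\label{eq:delta}
v(\chi)=\sum_{i\ge0}\ \sum_{p^i\psi=\chi}\delta(\psi).
\end{equation}

Multiplication by an integer prime to $p$ preserves $v$, and hence $\delta$. So $\delta(\psi)$ depends only on $K=\ker\psi$; call it $\delta_K$. The characters with kernel $K$ occur in \eqref{eq:delta} only if $\chi$ factors through $L/K$. In that case the number that occur is the order of the kernel of $\chi$ on $L/K$. Summing over the characters in $U$ proves (1).

For (2), sum \eqref{eq:delta} over the characters $\chi$ of order $p$. Every nonzero $\psi$ occurs exactly once. The $\nu(L)$ characters outside $p\widehat L$ have $\delta(\psi)=v(\psi)\ge v(I)$, and all other terms are nonnegative.

For (3), consider an orbit $P/P'$. If $L\not\le P'$, choose $\chi$ trivial on $P'$ and nontrivial on $L$. Then $e(\chi)\cdot[P/P']=0$ by Frobenius reciprocity, so $\phi[P/P']=0$. If $L\le P'$, then $[P/P']-|P/P'|$ is inflated from a class on $B(P/P')$ that vanishes on a point. It therefore lies in the ideal generated by Euler classes of characters of $P/P'$, and $\phi$ kills this ideal.
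\end{proof}

We use the valuative criterion for integral dependence~\cite[Propositions~1.1.5 and~6.8.2]{HS06}. Let $J$ be an ideal in a commutative ring. If $\phi(y)\in\phi(J)\cO$ for every homomorphism $\phi$ to a valuation ring $\cO$, then $y$ is integral over $J$. An equation of integral dependence then provides an integer $t$ with $y^{m+t}\in J^m$ for all $m\geq0$.

\begin{prop}\label{prop:integral}
Each of the following holds for some $t\geq 0$ and all $m\geq0$.
\begin{enumerate}
\item If $V$ and $W$ are representations of $P$ that satisfy \eqref{eq:iso} and $c(V,W)\le1$, then $e(W)^{m+t}$ is divisible by $e(V)^m$.
\item Let $y\in A(P)$ have augmentation zero and all marks in $\{0,p^a\}$. Let $\nu$ be a positive integer with $\nu\le\nu(L)$ whenever $|y^L|\neq0$. Then $y^{m+t}\in I^{a\nu m}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi$ have support $L$. In (1), if $W^L\ne0$ then $\phi e(W)=0$. Otherwise $V^L=0$ as well, and $w_{L/K}(V^K)\le w_{L/K}(W^K)$ for each cyclic quotient $L/K$. So $v(e(W))\ge v(e(V))$ by Lemma~\ref{lem:valuation}(1).

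In (2), Lemma~\ref{lem:valuation}(3) shows that $\phi(y)$ is $0$ or $p^a$. In the second case $L\neq1$, and $v(y)\ge a\nu\,v(I)$ by Lemma~\ref{lem:valuation}(2). In both parts the valuative criterion applies.
\end{proof}

\section{From complex bordism to the sphere}\label{sec:nil}

We now explain how vanishing in complex bordism leads to vanishing in stable homotopy. The input is the following form of the nilpotence theorem~\cite{DHS88}. It is due to Hopkins and Smith, and a proof is given in~\cite{Mat18}; see also~\cite[Appendix~B]{BHS23}.

\begin{thm}[Hopkins--Smith]\label{thm:HS}
Fix a prime $p$ and $\varepsilon>0$. For all sufficiently large $n$ and every connective $p$-local spectrum $T$, each element of $\pi_nT$ of Adams--Novikov filtration at least $\varepsilon n$ is zero.
\end{thm}

\noindent Recall that a composite of $s$ maps, each null after tensoring with $\MU$, has filtration at least $s$. The theorem can also be phrased as saying that the exponent of $\MU$-nilpotence of the $n$-truncated $p$-local sphere is $o(n)$. This is why the bound is uniform in $T$.

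\begin{defn}
Let $Q$ be a finite group. A map $g$ of Borel $Q$-spectra is \emph{negligible} if the following two conditions hold.
\begin{enumerate}
\item The underlying map of $g$ is null after inverting $|Q|$.
\item For each prime $p$ dividing $|Q|$ and each abelian $p$-subgroup $P\le Q$, the map $\MU_{(p)}\otimes g$ is null as a map of $\MU_{(p)}$-modules with $P$-action.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:vanish}
Fix $Q$ and $\varepsilon>0$. The following holds for all sufficiently large $n$. Let $X$ be a finite pointed $Q$-complex of dimension at most $n$, free away from the base point. Let $Y_s\to\dots\to Y_0$ be negligible maps, where $s\ge\varepsilon n$ and $Y_0$ is connective of finite type. Then the induced map $[X,Y_s]^Q\to[X,Y_0]^Q$ is zero.
\end{prop}

\begin{proof}
It suffices to check this after inverting $|Q|$ and after localizing at each prime dividing $|Q|$. The first case follows from condition (1) and the transfer. At a prime $p$, the transfer lets us replace $Q$ by a Sylow $p$-subgroup.

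Let $F$ be the manifold of complete flags in a faithful representation of $Q$, and let $f$ be its dimension. It is a finite $Q$-complex with abelian isotropy groups. Put $M_i=\MU_{(p)}\otimes Y_i$. We claim that $M_{i+f+1}\to M_i$ is $Q$-equivariantly null.

Each filtration quotient $(F^{(l)}/F^{(l-1)})\otimes M_{i+f+1}$ is a sum of modules induced from abelian subgroups. By condition (2), a map from such a module to $M_{j+1}$ becomes null in $M_j$. Induction over the $f+1$ skeleta shows that the composite
\[
F_+\otimes M_{i+f+1}\longrightarrow M_{i+f+1}\longrightarrow M_i
\]
is null. The first map has an equivariant section, by the projective bundle theorem applied over $BQ$. This proves the claim.

Let $T_i$ be the $p$-localized spectrum of $Q$-maps from $X$ to $Y_i$. Since $X$ is finite and free, this construction commutes with tensoring with $\MU$. Thus each map $T_{i+f+1}\to T_i$ is null after tensoring with $\MU$. The image of $\pi_0T_s$ in $\pi_0T_0$ therefore has filtration at least $\lfloor s/(f+1)\rfloor$. Since $\Sigma^nT_0$ is connective, Theorem~\ref{thm:HS} applies.
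\end{proof}

Long chains of negligible maps come from the next construction.

\begin{con}\label{con:power}
Let $\alpha\colon Z\to T$ be a map in a presentably symmetric monoidal stable $\infty$-category. Regard it as a filtered object, equal to $T$ in filtrations $\le0$, to $Z$ in filtration $1$, and to zero above. Let $\alpha^N_i$ be the $i$-th stage of its $N$-th tensor power for Day convolution. Explicitly,
\[
\alpha^N_i=\operatorname*{colim}_{J\subseteq\{1,\dots,N\},\ |J|\ge i}\ Z^{\otimes J}\otimes T^{\otimes J^c}.
\]
We have $\alpha_0^N=T^{\otimes N}$. The cofiber of $\alpha^N_{i+1}\to\alpha^N_i$ is a sum of copies of $Z^{\otimes i}\otimes C^{\otimes(N-i)}$, where $C$ is the cofiber of $\alpha$. The construction is natural in $\alpha$ and commutes with exact symmetric monoidal functors.
\end{con}

\begin{lem}\label{lem:power}
If $\alpha$ is null, then so is $\alpha^N_{i+1}\to\alpha^N_i$ for every $i\ge0$. Consequently, if $\alpha$ is a negligible map of Borel $Q$-spectra, then all of these maps are negligible.
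\end{lem}

\begin{proof}
If $\alpha$ is null, the filtered object is the sum of $T$, placed in filtrations $\le0$, and an object $Z'$ that is $Z$ in filtration $1$ and zero in every other filtration. The shift map of $Z'$ is null as a map of filtered objects, so the same holds for any tensor product with $Z'$. The only other summand of the tensor power is $T^{\otimes N}$, which vanishes in positive filtration.

For the second statement, apply the first after each of the symmetric monoidal functors that occur in the definition of a negligible map.
\end{proof}

\section{The rate of convergence}\label{sec:rate}

We prove the two inequalities in Theorem~\ref{thm:rate} separately. Note that $x$ vanishes in $\pi^0(BG^{(n)})[1/p]$, by the transfer, so its order is indeed a power of $p$.

\begin{prop}\label{prop:upper}
Let $\nu$ be a positive integer such that $\nu\le\nu(L)$ for all abelian $L$ with $|x^L|\ne0$. Then $\limsup e(n)/n\le 1/(2\nu)$.
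\end{prop}

\begin{proof}
Let $|G|=p^a$. Any integer valued function on conjugacy classes of subgroups becomes the mark function of an element of $A(G)$ after multiplication by $|G|$. So there is $y\in A(G)$ with mark $p^a$ where $x$ has a nonzero mark, and mark $0$ elsewhere. Then $xy=p^ax$, and hence $xy^k=p^{ak}x$. It is enough to show that suitable powers of $y$ vanish on large skeleta.

Choose $t$ so that Proposition~\ref{prop:integral}(2) holds for the restriction of $y$ to every abelian subgroup $P$. Fix $m\geq1$, put $d=2a\nu m$, and let $Z=EG^{(d-1)}$. Consider the maps of Borel $G$-spectra
\[
\beta\colon Z_+\to S^0,\qquad \alpha=y^{m+t}\circ\beta\colon Z_+\to S^0 .
\]
A product of $a\nu m$ Euler classes of characters vanishes on $Z/P$, which has dimension less than $d$. Also $y$ has underlying degree zero. Hence $\alpha$ is negligible.

Fix $\varepsilon>0$. For a positive integer $q$, put $s=\lceil\varepsilon q\rceil$ and $N=q+s$. The cofiber of $\beta$ is $d$-connective. By Construction~\ref{con:power}, the cofiber of $\beta^N_{s+1}\to S^0$ is then $dq$-connective. So the map $EG^{(dq-1)}_+\to S^0$ lifts to $\beta^N_{s+1}$. The evident map of arrows $\beta\to\alpha$ now shows that the restriction of $y^{(m+t)N}$ to $EG_+^{(dq-1)}$ factors through
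\[
\alpha^N_{s+1}\to\dots\to\alpha^N_0=S^0 .
\]
By Lemma~\ref{lem:power} and Proposition~\ref{prop:vanish}, this restriction is null for $q$ large.

Thus $e(dq-1)\le a(m+t)(q+s)$ for $q$ large. Since $e(n)$ is nondecreasing,
\[
\limsup_n\frac{e(n)}{n}\le\frac{(m+t)(1+\varepsilon)}{2\nu m}.
\]
Now let $\varepsilon\to0$ and $m\to\infty$.
\end{proof}

\begin{prop}\label{prop:lower}
If $L\leq G$ is abelian and $|x^L|\ne0$, then $e(n)\ge n/(2\nu(L))-O(1)$.
\end{prop}

\begin{proof}
Let $r\ge1$ be the rank of $L$. Let $E$ be a Lubin--Tate theory of height $r$ with finite residue field. Let $z_1,\dots,z_r\in E^0(BL)$ be the Euler classes of a basis of $\widehat L$.

We first compare the skeleton filtration with the powers of $(z_1,\dots,z_r)$. The basis gives a map from $BL$ to the classifying space of a torus, with fiber a torus. So the $E_2$-page of the Atiyah--Hirzebruch spectral sequence for $E^*(BL)$ is finitely generated over the Noetherian ring $E^*[z_1,\dots,z_r]$. The $z_i$ are permanent cycles of filtration $2$, so the associated graded of the skeleton filtration is finitely generated too. This filtration is complete and Hausdorff, because the $E$-cohomology groups of the skeleta are profinite. Hence there is a constant $C$ such that a class vanishing on $BL^{(n)}$ lies in $(z_1,\dots,z_r)^{\lceil(n-C)/2\rceil}$ for all $n\geq C$.

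Next let $D$ be the ring of level $\widehat L$-structures on the formal group of $E$~\cite{Dri74,Str97}. It is a local quotient of $E^0(BL)$, finite and flat over $E^0$. Over it, $[p](z)$ is a unit multiple of $\prod_{p\psi=0}(z-e(\psi))$. Modulo the $z_i$, the $p$-series is thus divisible by $z^{p^r}$, so the $z_i$ generate the maximal ideal $\mathfrak m$. Since $D$ has dimension $r$, it is regular with parameters $z_1,\dots,z_r$.

Let $v$ be the $\mathfrak m$-adic valuation on $D$. If $\psi\notin p\widehat L$, then $e(\psi)$ has a nonzero linear term, so $v(e(\psi))=1$. The factorization of the $p$-series gives
\[
v(e(\chi))=\sum_{p\psi=\chi}v(e(\psi))\quad\text{for } 0\neq\chi\in p\widehat L,
\qquad
v(p)=\sum_{\chi\text{ of order }p}v(e(\chi)).
\]
It follows that nontrivial characters have nonzero Euler classes in $D$, and that $v(p)=|\widehat L\setminus p\widehat L|=\nu(L)$.

Each orbit $[L/L']$ with $L'\ne L$ is annihilated by the Euler class of a nontrivial character. So $x$ maps to the nonzero integer $|x^L|$ in $D$. As $p^{e(n)}x$ vanishes on $BL^{(n)}$, we conclude that
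\[
e(n)\,\nu(L)+v(|x^L|)\ge\frac{n-C}{2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
If some abelian subgroup has a nonzero mark, combine Propositions~\ref{prop:upper} and~\ref{prop:lower} for such a subgroup with $\nu(L)$ minimal. Otherwise Proposition~\ref{prop:upper} applies to every $\nu$, and the limit is zero.
\end{proof}

\section{Maps between representation spheres}\label{sec:spheres}

In this section $G$ is any finite group, and $V$ and $W$ satisfy \eqref{eq:iso}. We start with the classical obstruction.

\begin{lem}\label{lem:Ktheory}
Suppose there is a $G$-map $S(V)\to S(W)$. If $H/K$ is cyclic of prime power order and $W^H=0$, then $w_{H/K}(V^K)\le w_{H/K}(W^K)$.
\end{lem}

\begin{proof}
Put $C=H/K$. There is a $C$-map $S(V^K)\to S(W^K)$, so the $K$-theory Euler class $\lambda_{-1}(W^K)$ vanishes on $S(V^K)$. By the Gysin sequence it is divisible by $\lambda_{-1}(V^K)$ in the representation ring of $C$. Evaluate at a generator $g$ of $C$, and let $\zeta$ be a primitive $|C|$-th root of unity. For $\chi$ nontrivial, the element $1-\chi(g)$ of $\bZ[\zeta]$ is a unit multiple of $(1-\zeta)^{|\ker\chi|}$. Comparing powers of $1-\zeta$ gives the inequality.
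\end{proof}

To construct maps we work in the $\infty$-category $\cC$ of presheaves of spectra on the orbit category of $G$, with the pointwise tensor product. A pointed $G$-space $X$ defines the presheaf $G/K\mapsto\Sigma^\infty X^K$. The value $Y(K)$ of a presheaf at $G/K$ is a Borel $W_GK$-spectrum. If a pointed $G$-complex $X$ has only cells of type $G/K$, then maps $X\to Y$ in $\cC$ are the same as Borel $W_GK$-maps $X^K\to Y(K)$.

Let $\sigma(j)$ be the least $k$ such that the composite
\[
S(jV)_+\longrightarrow S^0\xrightarrow{\ a_{kW}\ }S^{kW}
\]
is null in $\cC$. This is the stable analogue of $\kappa(j)$.

\begin{prop}\label{prop:stable}
If $c(V,W)\le1$, then $\inf_j\sigma(j)/j\le1$.
\end{prop}

\begin{proof}
Let $K\le G$, and let $P$ be an abelian subgroup of $W_GK$ of prime power order. The $P$-representations $V^K$ and $W^K$ satisfy the hypotheses of Proposition~\ref{prop:integral}(1), because subquotients of $P$ are subquotients of $G$. Choose one $t$ that works for all $K$ and $P$. Fix $m\geq1$, and put
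\[
V_1=mV,\qquad W_1=(m+t)W,\qquad \beta\colon S(V_1)_+\to S^0,\qquad \alpha=a_{W_1}\circ\beta .
\]

We claim that $\alpha(K)$ is a negligible map of Borel $W_GK$-spectra for every $K$. Its underlying map is null by \eqref{eq:iso}, since either $S(V_1^K)$ is empty or $S^{W_1^K}$ is connected. Under the Thom isomorphism, its class in $P$-equivariant $\MU_{(p)}$-cohomology is the restriction of $e(W_1^K)$ to $S(V_1^K)_{hP}$. This vanishes because $e(W_1^K)$ is divisible by $e(V_1^K)$.

Fix $\varepsilon>0$, and let $l$ be the number of conjugacy classes of subgroups of $G$. For a positive integer $q$, put $s=l\lceil\varepsilon q\rceil$ and $N=q+s$. Let $U\subseteq V_1^N$ be the set of vectors with at least $s+1$ nonzero components. It is covered by the open sets
\[
(V_1\setminus 0)^J\times V_1^{J^c},\qquad |J|\ge s+1,
\]
and this family is closed under intersection. The same is true on every fixed point set. Therefore $U_+\simeq\beta^N_{s+1}$ in $\cC$.

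A nonzero polynomial of degree less than $q$ with coefficients in $V_1$ vanishes at no more than $q-1$ points of $\bC$. So evaluation at $N$ distinct points defines a $G$-map $S(qV_1)\to U$. Using the map of arrows $\beta\to\alpha$, we find that $S(qV_1)_+\to S^{NW_1}$ factors through
\begin{equation}\label{eq:chain}
\alpha^N_{s+1}\to\alpha^N_s\to\dots\to\alpha^N_0=S^{NW_1}.
\end{equation}
By Lemma~\ref{lem:power}, each map in \eqref{eq:chain} is negligible at every $K$.

Filter $X=S(qV_1)$ by orbit types, as $\emptyset=X_0\subseteq\dots\subseteq X_l=X$, where $X_i$ is obtained from $X_{i-1}$ by attaching cells of a single type $G/K_i$. Divide the last $s$ maps of \eqref{eq:chain} into $l$ consecutive blocks of length $\lceil\varepsilon q\rceil$. We claim that for $q$ large, the map out of $X_+$ is null on $X_{i+}$ after passing through $i$ blocks.

Suppose this holds for $i-1$. Then the restriction to $X_{i+}$ factors through $X_i/X_{i-1}$. So it is given by a Borel $W_GK_i$-map out of a finite free complex of dimension at most $q\dim_{\mathbb R}V_1$. Each $\alpha_j^N(K_i)$ is connective of finite type. Hence Proposition~\ref{prop:vanish} shows that the next block kills this map, once $q$ is large. The claim follows.

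We have shown that $\sigma(qm)\le(q+l\lceil\varepsilon q\rceil)(m+t)$ for $q$ large. Thus
\[
\inf_j\frac{\sigma(j)}{j}\le(1+l\varepsilon)\frac{m+t}{m}.
\]
Let $\varepsilon\to0$ and $m\to\infty$.
\end{proof}

It remains to destabilize. The target $S(kW)$ may have very low connectivity compared with the dimension of the source. We avoid this problem by mapping first to a highly connected sphere.

\begin{prop}\label{prop:destab}
If $1\le i<j$, then $\kappa(j+i)\le\kappa(j)+\sigma(i)$.
\end{prop}

\begin{proof}
Put $X=S(jV\oplus iV)$, $k=\sigma(i)$ and $U=jV\oplus kW$. It suffices to construct a $G$-map $X\to S(U)=S(jV)*S(kW)$. We can then compose it with the join of a $G$-map $S(jV)\to S(\kappa(j)W)$ and the identity of $S(kW)$.

Cover $X$ by the open sets $X'\simeq S(jV)$ and $X''\simeq S(iV)$ on which the first and the second component is nonzero. In $\cC$, the map $a_{jV}$ is null on $X'_+$, and $a_{kW}$ is null on $X''_+$. So their product $a_U\colon X_+\to S^U$ factors through $X/(X'\cup X'')$, and is null.

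Let $\Pi$ be the presheaf of spaces whose value at $G/K$ is the space of paths in $\Omega^\infty\Sigma^\infty S^{U^K}$ from the image of $0$ to the base point. A nullhomotopy of $a_U$ on $X_+$ is a map $X\to\Pi$ of presheaves. Sending a unit vector to its ray defines a map $S(U)\to\Pi$. If $u=\dim_{\mathbb R}U^K\geq 2$, then at $G/K$ this is the stabilization map
\[
S^{u-1}\longrightarrow\Omega^\infty\Sigma^\infty S^{u-1}.
\]
It is $(2u-3)$-connected, by the Freudenthal theorem.

Suppose $X^K\ne\emptyset$, and let $d=\dim_{\mathbb R}V^K$. Then $d\ge2$ and $u\ge jd$, so
\[
\dim X^K=(j+i)d-1\le(2j-1)d-1\le 2u-3 .
\]
Hence $X\to\Pi$ lifts to $S(U)$, one equivariant cell at a time. By Elmendorf's theorem, the lift is represented by a $G$-map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BU}]
Lemma~\ref{lem:Ktheory} gives $\kappa(j)\ge c(V,W)j$.

For the upper bound, suppose first that $c(V,W)\le1$. Given $\varepsilon>0$, Proposition~\ref{prop:stable} provides $i$ with $\sigma(i)\le(1+\varepsilon)i$. By Proposition~\ref{prop:destab},
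\[
\kappa(i+1+qi)\le\kappa(i+1)+q(1+\varepsilon)i\qquad\text{for all } q\geq0 .
\]
Since $\kappa$ is nondecreasing and $\varepsilon$ is arbitrary, $\limsup\kappa(j)/j\le1$.

In general, let $a$ and $b$ be positive integers with $a/b\ge c(V,W)$. Then $c(bV,aW)\le1$. The first case, applied to this pair, gives $\limsup\kappa(j)/j\le a/b$. Taking the infimum over $a/b$ finishes the proof.
\end{proof}

\section{The Borsuk--Ulam constant of an abelian group}\label{sec:constant}

Let $G$ be an abelian group of exponent $p^a>1$. For $0\ne\chi\in\widehat G$, define
\[
\Psi(\chi)=\{\psi\in\widehat G\setminus p\widehat G:\ p^i\psi=\chi\text{ for some } i\ge0\}.
\]
This set is nonempty. The characters outside $p\widehat G$ are the generators of the maximal cyclic subgroups $C\le\widehat G$. Let $K_C$ be the kernel of such a generator. As in the proof of Lemma~\ref{lem:valuation}, the number of generators of $C$ in $\Psi(\chi)$ is $w_{G/K_C}(\chi^{K_C})$. Hence
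\begin{equation}\label{eq:count}
|\Psi(\chi)|=\sum_C w_{G/K_C}(\chi^{K_C}),
\end{equation}
where $C$ runs over the maximal cyclic subgroups of $\widehat G$.

\begin{lem}\label{lem:count}
If $\chi\in p^h\widehat G\setminus p^{h+1}\widehat G$, then $|\Psi(\chi)|=1+(1-1/g_1)(g_1+\dots+g_h)$.
\end{lem}

\begin{proof}
The equation $p^i\psi=\chi$ has $g_i$ solutions for $0\le i\le h$, and none for $i>h$. The solutions in $p\widehat G$ are the images under multiplication by $p$ of the solutions of $p^{i+1}\psi'=\chi$. There are $g_{i+1}/g_1$ of these if $i<h$, and none if $i=h$. Subtract and sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Let $\omega$ be the number on the right side of the theorem. By Lemma~\ref{lem:count} it is the largest value of $|\Psi(\chi)|$.

Suppose there is a $G$-map $S(V)\to S(W)$ of real representation spheres with $W^G=0$. Joining the map with itself, we may replace $V$ and $W$ by their complexifications. Sum the inequalities of Lemma~\ref{lem:Ktheory} over the quotients $G/K_C$ and use \eqref{eq:count}. This gives
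\[
\dim_{\bC} V\le\sum_{\chi\subseteq V}|\Psi(\chi)|\le\sum_{\chi\subseteq W}|\Psi(\chi)|\le\omega\dim_{\bC} W,
\]
where characters are counted with multiplicity. So $b_G(n)\ge n/\omega$.

For the converse, choose $0\neq\chi\in p^{a-1}\widehat G$, and let $W_0$ be the sum of all characters of order $p$. For $m\geq1$ put
\[
V=\bigoplus_{\psi\in\Psi(\chi)}\psi,\qquad W=m\chi\oplus W_0 .
\]
Then $\dim_\bC V=\omega$. Every proper subgroup fixes a nonzero vector of $W_0$, so \eqref{eq:iso} holds and only $H=G$ occurs in $c(V,W)$.

Let $G/K$ be cyclic with $V^K\neq0$. Its character group contains a generator of a maximal cyclic subgroup $C$, so it equals $C$. Thus $V^K$ is the sum of the generators of $C$ that lie in $\Psi(\chi)$. These are faithful characters of $G/K$, so
\[
w_{G/K}(V^K)=w_{G/K}(\chi)\le \frac{w_{G/K}(W^K)}{m} .
\]
Hence $c(V,W)\le1/m$, and Theorem~\ref{thm:BU} gives
\[
\limsup_n\frac{b_G(n)}{n}\le\frac{m+\dim_\bC W_0}{m\,\omega}.
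\]
Let $m\to\infty$.
\end{proof}

\end{document}
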